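\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On non-attainment of the conformal dimension for the pillow space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pillow space, the two-dimensional self-similar space obtained from a square by repeatedly doubling the middle ninth, is not quasisymmetric to any Ahlfors regular Loewner space and does not attain its Ahlfors regular conformal dimension. This decides the question studied by David and Eriksson-Bique in [arXiv:2408.17279]: the conclusion of Kleiner's conjecture fails for this space. The proof blows up an energy measure at a point of positive density, as in the singularity theorem of Kajino and Murugan. It then excludes the limit by a boundary point argument for $Q$-harmonic functions with $Q>2$ that needs no strong comparison principle.
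\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of quasiconformal maps on metric spaces rests on one inequality. Following Heinonen and Koskela \cite{HK}, an Ahlfors $Q$-regular space is called \textbf{$Q$-Loewner} if there is a positive decreasing function $\phi$ such that
\begin{equation}\label{e:loewner}
\Mod_Q(E,F)\geq\phi\Bigl(\frac{\dist(E,F)}{\min\{\diam E,\diam F\}}\Bigr)
\end{equation}
for all disjoint non-degenerate continua $E,F$. Here $\Mod_Q(E,F)$ is the $Q$-modulus of the family of curves joining $E$ to $F$. Such spaces satisfy a Poincar\'e inequality and carry a first-order calculus \cite{HK,Che}. A basic problem is to decide whether a given self-similar space becomes Loewner after a quasisymmetric change of metric. For boundaries of hyperbolic groups this problem is closely tied to Cannon's conjecture \cite{BoK}. Kleiner \cite[Conjecture 7.5]{Kle} proposed that, for approximately self-similar spaces, it should suffice to verify a discrete version of \eqref{e:loewner}, the \textbf{combinatorial Loewner property}; see also \cite{BK}.

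This paper treats the \textbf{pillow space}. Cut a square into nine equal squares, glue a second copy of the middle one along its boundary, and repeat the operation in each of the ten resulting squares. The limit has topological dimension two and Hausdorff dimension $\log10/\log3$. It is approximately self-similar and has the combinatorial Loewner property \cite{AEB2}, so Kleiner's conjecture predicts that it is quasisymmetric to a Loewner space.

The conjecture is known to fail in general. The first counterexamples, due to Anttila and Eriksson-Bique \cite{AEB1}, are topologically one-dimensional; see \cite{AER} for the attainment problem on Laakso-type spaces. The same authors later proved that the Cartesian powers $\mathbb S^k$, $k\geq2$, of the Sierpi\'nski carpet do not attain their conformal dimension \cite{AEB3}, by an argument based on energy measures and the product structure.

The closest earlier work is that of David and Eriksson-Bique \cite{DEB}, who singled out the pillow space as a two-dimensional example beyond the reach of \cite{AEB1}. They proved that \emph{if} it is quasisymmetric to a Loewner space, then a quasisymmetric image of the square carries a Poincar\'e inequality and has analytic dimension one, as asked for by Kleiner and Schioppa \cite{KS}. Whether this hypothesis holds was left open. Our main result (Theorem \ref{t:main}) shows that it does not.

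The proof starts from the argument by which Kajino and Murugan \cite{KM20} proved the singularity of energy measures under sub-Gaussian heat kernel estimates. They look at a point where the energy measure of a harmonic function has positive density. There a Poincar\'e inequality and a reverse Poincar\'e inequality determine the oscillation of the function on all small balls, and summing these oscillations along a chain contradicts the anomalous scaling.

In our setting a Loewner metric supplies a measure to which the $Q$-energy measure is not singular. The same steps then give a $Q$-harmonic function $h$ whose oscillation on every square is comparable to a diameter. This time the anomalous scaling is confined to special lines, the \emph{mid-lines}, which run through the centres of pillows at all scales. If $h$ were constant on a mid-line, its oscillations along that line would have too small a sum.

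To exploit this we compare $h$ with its mirror image at an extremum on a mid-line. The usual tool for such a comparison is a Harnack inequality for the difference of two solutions. It is not available here, because the linearized energy is quadratic while the space only provides a Poincar\'e inequality with exponent $Q>2$. We use instead a weighted energy estimate together with planar topology (Proposition \ref{p:contact}).

Several ingredients have precedents. The link between optimal metrics and energy measures was developed in \cite{KM23} for diffusions and in \cite{MS} for $p$-energies. Our blow-ups are analogues of the generalized linear functions of Cheeger \cite{Che}. Reflection and folding arguments on symmetric fractals go back to Barlow and Bass \cite{BB} and, for modulus, to \cite{BK}. Studying the extremal ratio of two solutions at a boundary point is a standard device in free boundary problems \cite{CS}. The proof of Harnack's inequality in Lemma \ref{l:harmonic} is the classical one for the conformally invariant exponent.

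Section \ref{s:frame} defines the space and states the main result. Section \ref{s:harm} derives estimates for harmonic functions from a hypothetical Loewner metric, and Section \ref{s:blow} carries out the blow-up. Section \ref{s:mid} studies mid-lines, and Section \ref{s:non} reaches the contradiction. Two routine facts are proved in Appendix \ref{s:app}.

\begin{notation}
We adopt the following conventions.
\begin{itemize}
\item[(a)] $a\lesssim b$ means $a\leq Cb$, where $C$ is independent of the squares, levels and functions involved. We write $a\asymp b$ if $a\lesssim b\lesssim a$.
\item[(b)] $\osc_Ef:=\sup_Ef-\inf_Ef$, $f^+:=\max\{f,0\}$ and $f^-:=(-f)^+$.
\item[(c)] $Q':=Q/(Q-1)$, and $\A(\xi):=|\xi|^{Q-2}\xi$ for $\xi\in\mathbb R^2$.
\item[(d)] $S:=[0,1]^2$, and $S^\circ$ is its interior.
\end{itemize}
\end{notation}

\section{Framework and the main result}\label{s:frame}

\subsection{The pillow space and the weighted square}

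Let $\W_n$ be the set of the $9^n$ closed squares of side $3^{-n}$ in the triadic grid of $S$. For $w\in\W_n$ we call $|w|:=n$ the \emph{level} of $w$. We write $F_w$ for the homothety of $S$ onto $w$, and $\W_k(w)$ for the set of squares in $\W_{n+k}$ contained in $w$. For an odd integer $a$, we let $aw$ be the intersection of $S$ with the square concentric to $w$ and $a$ times as large.

A square is \emph{central} if it is the middle one of the nine children of its parent. Set
\[
m_w:=2^{\#\{\text{central squares containing }w\}}.
\]
Then $m_{F_w(w')}=m_wm_{w'}$ and $\sum_{w\in\W_n}m_w=10^n$. Moreover,
\begin{equation}\label{e:mult}
m_w\leq2m_{w'}\qquad\text{if $|w|=|w'|$ and $w\cap w'\neq\emptyset$},
\end{equation}
because after the first level at which the ancestors of $w$ and $w'$ differ, none of them is central.

\begin{definition}[{\cite[Sections 1.3 and 3]{DEB}}]
Let $X_0:=S$. Obtain $X_{n+1}$ from $X_n$ by cutting each square into nine and gluing a second copy of the middle one along its boundary. Give each $X_n$ its path metric. The \textbf{pillow space} $(X,d_0)$ is the inverse limit under the maps $X_{n+1}\to X_n$ that identify the two copies.

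A \emph{cell} of level $n$ is the preimage in $X$ of one of the $10^n$ squares of $X_n$. A \emph{flip} is the isometry that exchanges the two copies in all the pairs created at one given step.
\end{definition}

Let $\pi:X\to S$ be the projection. We use three facts that are immediate from the construction.
\begin{itemize}
\item[(P1)] Exactly $m_w$ cells project onto $w$, and the group generated by the flips permutes them transitively. Each of them contains $m_{w'}/m_w$ cells over a given square $w'\subset w$.
\item[(P2)] A cell of level $n$ has diameter $\asymp3^{-n}$ and contains a ball of radius $\asymp3^{-n}$ that meets no other cell of level $n$. It meets boundedly many cells of level $n$ and has distance $\gtrsim3^{-n}$ from the others.
\item[(P3)] Choosing one copy in every pair gives an isometric embedding $\iota:S\to X$ with $\pi\circ\iota=\mathrm{id}$. Each $\iota(w)$ lies in a cell over $w$. The set $\iota(S)$ is porous, since it misses the inner balls of the other copies.
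\end{itemize}

\subsection{Loewner spaces and conformal dimension}

We refer to \cite{Hei} for quasisymmetric maps and modulus. Loewner spaces are always understood to be Ahlfors $Q$-regular with $Q>1$, and to carry their $Q$-dimensional Hausdorff measure. The \textbf{Ahlfors regular conformal dimension} of a metric space is the infimum of the dimensions of its Ahlfors regular quasisymmetric images. It is \emph{attained} if this infimum is a minimum.

We quote two known results. The second is needed only for Theorem \ref{t:main}-(b).

\begin{proposition}[{\cite[Proposition 1.6]{DEB}}]\label{p:sym}
If $(X,d_0)$ is quasisymmetric to a $Q$-Loewner space, then there is a metric $\theta$ on $X$ such that $(X,\theta)$ is $Q$-Loewner, the identity $(X,d_0)\to(X,\theta)$ is quasisymmetric, and all flips are isometries of $\theta$.
\end{proposition}

\begin{proposition}\label{p:clp}
\begin{itemize}
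\item[(a)] \textup{(\cite{AEB2}; see \cite[Theorem 1.3]{DEB})} The space $(X,d_0)$ is approximately self-similar and has the combinatorial Loewner property.
\item[(b)] \textup{(See \cite[Section 1.6]{CE})} If a compact space with these two properties attains its Ahlfors regular conformal dimension, then it is quasisymmetric to a Loewner space.
\end{itemize}
\end{proposition}

\subsection{Statement of the main result}

\begin{theorem}\label{t:main}
Let $(X,d_0)$ be the pillow space.
\begin{itemize}
\item[(a)] \textup{(No Loewner metric)} $(X,d_0)$ is not quasisymmetric to a $Q$-Loewner space for any $Q>1$.
\item[(b)] \textup{(Non-attainment)} $(X,d_0)$ does not attain its Ahlfors regular conformal dimension.
\end{itemize}
\end{theorem}

\begin{remark}
Of the two alternatives in \cite{DEB}, Theorem \ref{t:main} establishes the first, namely that the pillow space is a counterexample to Kleiner's conjecture. It makes no assertion about the question of \cite{KS}. Our proof uses the planarity of $S$, and does not cover the higher-dimensional pillow spaces mentioned in \cite[Section 1.5]{DEB}.
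\end{remark}

\subsection{Outline of the proof}

Assume that a Loewner metric exists. We work on $S$ with Euclidean $Q$-energies weighted by the multiplicities $m_w$. These energies are exactly self-similar and symmetric, and the Loewner metric gives estimates for them that are uniform in the level (Lemmas \ref{l:lower} and \ref{l:harmonic}). Blowing up a harmonic function yields what we call a \emph{flat} function (Proposition \ref{p:flat}).

A folding argument shows that the negative part of a flat function decays quickly towards a mid-line on which the function is non-negative (Lemma \ref{l:decay}). It follows that a flat function is never nearly constant on a mid-line (Lemma \ref{l:light}), and then that it has no one-sided extremum there (Proposition \ref{p:contact}). So it is monotone along horizontal and vertical lines. A second blow-up shows that this is impossible (Proposition \ref{p:none}).

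\section{Harmonic functions on the weighted square}\label{s:harm}

\begin{assumption}\label{a:loewner}
From now on, $\theta$ is a metric as in Proposition \ref{p:sym}, $\mu$ is its $Q$-dimensional Hausdorff measure, and $\nu:=\pi_*\mu$. We let $\ell_w$ denote the common $\theta$-diameter of the cells over $w$.
\end{assumption}

By (P2) and quasisymmetry, a cell over $w$ contains a $\theta$-ball of radius $\asymp\ell_w$, and has $\theta$-distance $\gtrsim\ell_w$ from the cells of its level that it does not meet. Using also Ahlfors regularity and the power bounds for quasisymmetric maps of connected spaces \cite[Chapter 11]{Hei}, we obtain $\alpha>0$ such that, for all $w$ and $k$,
\begin{align}
&\ell_w\asymp\ell_{w'}\quad\text{if $w'$ is a child of $w$, or $|w'|=|w|$ and $w\cap w'\neq\emptyset$},\label{e:l1}\\
&\ell_{w'}\lesssim3^{-\alpha k}\ell_w\quad\text{if $w'\in\W_k(w)$},\label{e:l2}\\
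&\nu(w)\asymp m_w\ell_w^Q\asymp\sum_{w'\in\W_k(w)}m_{w'}\ell_{w'}^Q.\label{e:l3}
\end{align}
In particular, $\nu$ is doubling for the Euclidean metric. If $I\subset w$ is a segment of length at least $3^{-|w|-1}$, then the triangle inequality along $\iota(I)$ gives
\begin{equation}\label{e:l4}
\sum_{w'\in\W_k(w),\ w'\cap I\neq\emptyset}\ell_{w'}\gtrsim\ell_w.
\end{equation}

Fix a small $\varepsilon_0>0$, and let $\hat\sigma$ be the $\theta$-neighbourhood of radius $\varepsilon_0\ell_{\pi(\sigma)}$ of a cell $\sigma$. We choose $\varepsilon_0$ so that, among the cells of the same level, $\hat\sigma$ meets only those that intersect $\sigma$. For a family $\Sigma$ of cells of level $N$ and a function $f$ continuous on their projections, set
\begin{equation}\label{e:rho}
\rho:=\sum_{\sigma\in\Sigma}\frac{\osc_{\pi(\sigma)}f}{\varepsilon_0\ell_{\pi(\sigma)}}\one_{\hat\sigma}.
\end{equation}
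Then
\begin{equation}\label{e:rho2}
\int_X\rho^Q\,d\mu\lesssim\sum_{\sigma\in\Sigma}\bigl(\osc_{\pi(\sigma)}f\bigr)^Q
\qquad\text{and}\qquad
\int_\gamma\rho\,ds\geq\osc_\gamma(f\circ\pi)
\end{equation}
for every rectifiable curve $\gamma$ that is covered by $\Sigma$ and lies in no single $\hat\sigma$. The first inequality follows from bounded overlap. For the second, $\gamma$ has length at least $\varepsilon_0\ell_{\pi(\sigma)}$ in $\hat\sigma$ whenever it meets $\sigma$, and the intervals $f(\pi(\sigma))$ of these cells cover $f(\pi(\gamma))$.

\begin{lemma}\label{l:lower}
There is an odd integer $A\geq3$ with the following property. Let $N\geq|w|$ and $t>0$, and let $E,F\subset3w$ be continua of diameter at least $\frac123^{-|w|}$. If $f$ is continuous on $Aw$ and $\min_Ff-\max_Ef\geq t$, then
\begin{equation}\label{e:lower}
\sum_{w'\in\W_N,\ w'\subset Aw}m_{w'}\bigl(\osc_{w'}f\bigr)^Q\gtrsim m_wt^Q.
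\end{equation}
\end{lemma}

\begin{proof}
The continua $\iota(E)$ and $\iota(F)$ have $\theta$-diameter $\gtrsim\ell_w$ and lie in a ball of radius $\lesssim\ell_w$. By \eqref{e:loewner}, the curves joining them have modulus $\gtrsim1$. Those that leave the concentric ball $B$ of radius $M\ell_w$ have modulus $\lesssim(\log M)^{1-Q}$ by \cite[Lemma 3.14]{HK}. So, for a fixed large $M$, the curves joining them inside $B$ have modulus $\gtrsim1$.

The ball $B$ meets boundedly many cells of level $|w|$, and we choose $A$ so that these project into $Aw$. Let $\Sigma$ consist of the cells of level $N$ that meet $B$. By (P1) and \eqref{e:mult}, the left-hand side of \eqref{e:lower} is $\gtrsim m_w\sum_{\sigma\in\Sigma}(\osc_{\pi(\sigma)}f)^Q$.

If one of our curves lies in a single $\hat\sigma$, then it meets boundedly many cells, and one term of this sum is $\gtrsim t^Q$. Otherwise $\rho/t$ is admissible for the modulus, and the sum is $\gtrsim t^Q$ by \eqref{e:rho2}.
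\end{proof}

\begin{lemma}\label{l:Q}
We have $2<Q<\log10/\log3<2.1$.
\end{lemma}

\begin{proof}
The porous set $\iota(S)$ has no density point, so it is $\mu$-null. It has topological dimension two and hence positive two-dimensional Hausdorff measure. Thus $Q>2$.

Take $t_0,t_1,t_2>0$ with sum one. Let $f$ be the piecewise linear function of the first coordinate that increases by $t_{i_1}\cdots t_{i_N}$ across the column with ternary digits $i_1,\dots,i_N$. Lemma \ref{l:lower}, applied to two opposite sides of $S$, gives $(3t_0^Q+4t_1^Q+3t_2^Q)^N\gtrsim1$ for all $N$. Hence $3t_0^Q+4t_1^Q+3t_2^Q\geq1$. The minimum of this expression is not attained at $t_0=t_1=t_2$, so $10\cdot3^{-Q}>1$.
\end{proof}

For $N\geq0$ define
\[
dm_N:=3^{N(2-Q)}\sum_{w\in\W_N}m_w\one_w\,dz,\qquad\E_N(f;U):=\int_U|\nabla f|^Q\,dm_N.
\]
Since $Q>2$, functions in $W^{1,Q}$ are continuous, and Morrey's inequality gives
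\begin{equation}\label{e:morrey}
m_w\bigl(\osc_wf\bigr)^Q\lesssim\E_N(f;w)\qquad\text{for }w\in\W_N.
\end{equation}
\emph{Thus Lemma \ref{l:lower} holds with $\E_N(f;Aw)$ on the left of \eqref{e:lower}}, and we use it in this form from now on. In the other direction, Proposition \ref{p:cutoff} provides, for each fixed odd $a$ and all $N\geq|w|$, a Lipschitz \emph{cutoff function} $\eta:S\to[0,1]$ with
\begin{equation}\label{e:cutoff}
\eta=1\text{ on }aw,\qquad\eta=0\text{ on }S\setminus(a+2)w,\qquad\E_N(\eta;S)\lesssim m_w.
\end{equation}

\begin{definition}
Let $U\subset S^\circ$ be open. A function $u\in W^{1,Q}_{\mathrm{loc}}(U)$ is \emph{$N$-harmonic} if $\int\A(\nabla u)\cdot\nabla\varphi\,dm_N=0$ for all compactly supported $\varphi\in W^{1,Q}(U)$. A function $h$ is \emph{harmonic} on $U$ if it is a locally uniform limit of $N_j$-harmonic functions $h_j$ with $N_j\to\infty$. We call the $h_j$ \emph{approximants} of $h$.
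\end{definition}

If $u$ is $N$-harmonic in the interior of $w$ and $N\geq|w|$, then $u\circ F_w$ is $(N-|w|)$-harmonic. So harmonicity is preserved by composition with $F_w$. By a diagonal argument it is also preserved by locally uniform limits.

Let $u$ be a difference of two $N$-harmonic functions on $U$, or a locally uniform limit of such differences. The comparison principle \cite[Chapter 3]{HKM} gives the following for both $u$ and $-u$.
\begin{itemize}
\item[(MP)] If $O$ is open with compact closure in $U$, then $\max_{\overline O}u=\max_{\partial O}u$. Consequently, if $B\subset U$ is a closed rectangle, $z\in B$ and $t<u(z)$, then a path in $B\cap\{u>t\}$ joins $z$ to $\partial B$.
\end{itemize}

\begin{lemma}\label{l:harmonic}
Let $u$ be $N$-harmonic on $U$ and let $N\geq|w|$.
\begin{itemize}
\item[(a)] \textup{(Poincar\'e inequality)} If $Aw\subset U$, then $m_w(\osc_wu)^Q\lesssim\E_N(u;Aw)$.
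\item[(b)] \textup{(Reverse Poincar\'e inequality)} If $3w\subset U$, then $\E_N(u;w)\lesssim m_w(\osc_{3w}u)^Q$.
\item[(c)] \textup{(Harnack inequality)} If $(A+2)w\subset U$ and $u\geq0$ there, then $\sup_wu\lesssim\inf_wu$.
\end{itemize}
Part \textup{(c)} also holds for harmonic functions.
\end{lemma}

\begin{proof}
(a) By (MP), there are paths from $w$ to $\partial(3w)$ on which $u>\max_wu-\varepsilon$ and $u<\min_wu+\varepsilon$, respectively. Apply Lemma \ref{l:lower} and let $\varepsilon\downarrow0$.

(b) Test the equation with $\eta^Q(u-\min_{3w}u)$, where $\eta$ is as in \eqref{e:cutoff} with $a=1$, and use H\"older's inequality.

(c) We may add a small positive constant to $u$. Testing with $\eta^Qu^{1-Q}$, where now $a=A$, gives $\E_N(\log u;Aw)\lesssim m_w$. The proof of (a) applies to $\log u$ and shows $\osc_w\log u\lesssim1$. The inequality passes to locally uniform limits.
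\end{proof}

\section{Blow-up of an energy measure}\label{s:blow}

\begin{definition}
Let $K\geq1$. Let $h$ be a non-constant continuous function on $S$ that is harmonic on $S^\circ$, and put $d_w:=\osc_wh$. We call $h$ \textbf{$K$-flat} if the following hold for all $w$ and $k$.
\begin{itemize}
\item[(F1)] $d_w\leq Kd_{w'}$ if $w'$ is a child of $w$, or $|w'|=|w|$ and $w\cap w'\neq\emptyset$.
\item[(F2)] $d_{w'}\leq K3^{-\alpha k}d_w$ if $w'\in\W_k(w)$.
\item[(F3)] $\sum_{w'\in\W_k(w)}m_{w'}d_{w'}^Q\leq Km_wd_w^Q$.
\item[(F4)] $K\sum_{w'\in\W_k(w),\ w'\cap I\neq\emptyset}d_{w'}\geq d_w$ for each segment $I\subset w$ of length at least $3^{-|w|-1}$.
\end{itemize}
\end{definition}

The class of $K$-flat functions is invariant under the symmetries of $S$ and under the maps $h\mapsto b\,h\circ F_w+b'$ with $b\neq0$. By (F2) and the Arzel\`a--Ascoli theorem,
\begin{equation}\label{e:compact}
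\text{the $K$-flat functions with $d_S=1$ and $\|h\|_{\infty}\leq1$ form a compact subset of $C(S)$.}
\end{equation}

We recall the differentiation lemma that drives the argument of \cite{KM20}.

\begin{lemma}[{\cite[Lemma 3.1]{KM20}}]\label{l:zoom}
Let $\Gamma$ be a finite Borel measure on $S$, and let $\kappa$ be the density of its absolutely continuous part with respect to the doubling measure $\nu$. Let $\delta_0\in(0,1)$. For $\nu$-a.e.\ $z$ with $\kappa(z)>0$ and all sufficiently small $r$,
\[
\tfrac12\kappa(z)\leq\frac{\Gamma(B(z',\delta r))}{\nu(B(z',\delta r))}\leq2\kappa(z)\qquad\text{for all $z'\in B(z,r)$ and $\delta\in[\delta_0,1]$.}
\]
\end{lemma}

\begin{proposition}\label{p:flat}
Under Assumption \ref{a:loewner} there is a $K$-flat function for some $K$.
\end{proposition}

\begin{proof}
Let $u_N$ minimize $\E_N(\cdot\,;S)$ among the functions equal to $0$ on the left side of $S$ and to $1$ on the right side. Then $0\leq u_N\leq1$, and $u_N$ is $N$-harmonic on $S^\circ$. Comparison with a maximum of three cutoff functions of level one gives $\E_N(u_N;S)\lesssim1$. By Proposition \ref{p:equi} we may pass to a subsequence along which $u_N$ converges locally uniformly to a harmonic function $u$, and $|\nabla u_N|^Qm_N$ converges weakly on $S$ to a measure $\Gamma$.

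The function $u$ is not constant. Otherwise, by symmetry, we may assume that its value is at least $\frac12$. Consider the $3^n-2$ squares $w\in\W_n$ along the left side of $S$ that contain no corner of $S$. Lemma \ref{l:lower}, applied to their vertical sides, gives $\E_N(u_N;Aw)\gtrsim1$ for large $N$. Summing over $w$ contradicts the energy bound when $n$ is large.

Next we show that $\Gamma$ is not singular with respect to $\nu$. Choose segments $E,F\subset S^\circ$ and $t>0$ such that $\min_Fu_N-\max_Eu_N\geq t$ for large $N$. Define $\rho_N$ by \eqref{e:rho}, using $f=u_N$ and all cells of level $N$. By \eqref{e:rho2} and \eqref{e:morrey}, the $\rho_N$ are bounded in $L^Q(\mu)$, and for every compact $Z\subset S$,
\[
\limsup_N\int_{\pi^{-1}(Z)}\rho_N^Q\,d\mu\lesssim\Gamma(Z).
\]
Suppose that $\Gamma\perp\nu$. Then $Z$ can be chosen with $\Gamma(Z)=0$ and $\nu(S\setminus Z)$ arbitrarily small. H\"older's inequality gives $\rho_N\to0$ in $L^1(\mu)$, hence weakly in $L^Q(\mu)$. By Mazur's lemma, convex combinations of the $\rho_N$ with large $N$ tend to $0$ in $L^Q(\mu)$. After division by $t$ these combinations are admissible for the curves joining $\iota(E)$ to $\iota(F)$. This contradicts \eqref{e:loewner}.

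The porous set $\partial S$ is $\nu$-null. We can therefore choose $z\in S^\circ$ with $\kappa:=\kappa(z)\in(0,\infty)$ at which Lemma \ref{l:zoom} holds for every $\delta_0$. Let $z\in w_n\in\W_n$. Fix $k$, let $n$ be large, and let $w\subset w_n$ have level at most $n+k$. Denote the central child of $w$ by $w^c$. Lemma \ref{l:zoom}, the doubling property and \eqref{e:l3} give
\[
\Gamma(Aw)\lesssim\kappa m_w\ell_w^Q\lesssim\Gamma(\operatorname{int}w^c),
\]
with constants independent of $k$. Since $3w^c=w$, Lemma \ref{l:harmonic}-(a),(b) gives in the limit
\[
\Gamma(\operatorname{int}w^c)\lesssim m_w\bigl(\osc_wu\bigr)^Q\lesssim\Gamma(Aw).
\]
Thus $\osc_wu\asymp\kappa^{1/Q}\ell_w$.

It follows that the harmonic functions $h^{(n)}:=(u\circ F_{w_n}-u(z))/(\kappa^{1/Q}\ell_{w_n})$ satisfy
\[
\osc_wh^{(n)}\asymp\ell_{F_{w_n}(w)}/\ell_{w_n}
\]
for each fixed $w$ and all large $n$, with constants independent of $w$. By \eqref{e:l2}, a subsequence converges uniformly on $S$. The limit is harmonic and non-constant, and \eqref{e:l1}--\eqref{e:l4} give (F1)--(F4).
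\end{proof}

We fix this $K$, say \emph{flat} for $K$-flat, and allow implicit constants to depend on $K$. By (F1) and \eqref{e:mult}, squares whose sizes are comparable and whose distance is at most a constant times their size have comparable $d_w$ and $m_w$. We use this without further comment. For example, if $a$ is a fixed odd integer and $(a+2)w\subset S^\circ$, then Lemma \ref{l:harmonic}-(b) gives
\begin{equation}\label{e:energy}
\E_{N_j}(h_j;aw)\lesssim m_wd_w^Q\qquad\text{for all large $j$,}
\end{equation}
where the $h_j$ are approximants of a flat function $h$.

\section{Decay towards a mid-line}\label{s:mid}

A \textbf{mid-line} is the vertical line $L$ through the centre of a triadic square. An \emph{$L$-square} is a triadic square whose centre lies on $L$. The $L$-squares of a given sufficiently large level form a full column of $S$. The reflection in $L$ preserves $m_N$ on this column whenever $N$ is at least that level.

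\begin{lemma}\label{l:decay}
Let $h$ be flat and let $W$ be an $L$-square with $7W\subset S^\circ$. If $h\geq0$ on $L\cap7W$, then for all $k\geq1$,
\begin{equation}\label{e:decay}
\sum_{w\in\W_k(W),\ w\text{ an $L$-square}}m_w\bigl(\sup_wh^-\bigr)^Q\lesssim k^33^{-k}m_Wd_W^Q.
\end{equation}
\end{lemma}

\begin{proof}
Put $n:=|W|$ and $M:=m_Wd_W^Q$. Let $h_j$ be approximants of $h$. Choose $\varepsilon_j\to0$ so that $f_j:=(h_j+\varepsilon_j)^-$ vanishes on $L\cap7W$. The function $f_j$ is a subsolution, that is,
\begin{equation}\label{e:sub}
\int\A(\nabla f_j)\cdot\nabla\varphi\,dm_{N_j}\leq0\qquad\text{for $\varphi\geq0$ in $W^{1,Q}$ with compact support in $S^\circ$.}
\end{equation}

We first choose where to cut off in the vertical direction. For $k$ at least some constant $k_0$, there are $\gtrsim3^k/k^2$ $L$-squares of level $n+k$ whose centres lie above $3W$ at a distance between $3^{-n}/(k+1)$ and $3^{-n}/k$. There are as many below $3W$. By (F3) we can pick one square $w_k^+$ above and one square $w_k^-$ below with
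\[
m_{w_k^\pm}d_{w_k^\pm}^Q\lesssim\beta_k:=k^23^{-k}M.
\]
Let $J_k$ be the interval between the heights of their centres, so that $J_k\subset J_{k-1}$. Let $x$ denote the horizontal coordinate measured from $L$, and put
\[
s_k:=\tfrac123^{-n-k},\qquad\Pi_k:=[-s_k,s_k]\times J_k,\qquad\Theta_k:=\limsup_j\E_{N_j}(f_j;\Pi_k).
\]
By \eqref{e:energy}, $\Theta_{k_0}\lesssim M$. We claim that
\begin{equation}\label{e:rec}
\Theta_k\leq\tfrac13\Theta_{k-1}+C\beta_k\qquad\text{for }k>k_0.
\end{equation}

Fix $k$ and a large $j$, and write $f:=f_j$ and $s:=s_k$. For $i=1,2,3$ put
\[
P_i:=[(i-1)s,is]\times J_k,\qquad E_i:=\E_{N_j}(f;P_i).
\]
Let $\sigma_1:P_2\to P_1$ and $\sigma_2:P_3\to P_2$ be the reflections in $\{x=s\}$ and $\{x=2s\}$. The map $\sigma_2$ preserves $m_{N_j}$. The map $\sigma_1$ does not decrease its density. Indeed, in each row of level $n+k$ the $L$-square and its right neighbour have the same parent, and only the former can be central.

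Consider the two non-negative functions on $P:=P_1\cup P_2\cup P_3$ given by
\[
\varphi_1:=\begin{cases}f&\text{on }P_1,\\f\circ\sigma_1&\text{on }P_2,\\0&\text{on }P_3,\end{cases}
\qquad
\varphi_2:=\begin{cases}f&\text{on }P_1\cup P_2,\\(f\circ\sigma_2-f\circ\sigma_1\circ\sigma_2)^+&\text{on }P_3.\end{cases}
\]
Since $f=0$ on $\{x=0\}$, both are continuous and vanish on the two vertical sides of $P$.

Let $\eta^\pm$ be cutoff functions equal to one on $3w_k^\pm$ and supported in $5w_k^\pm$. Then $\varphi_i(1-\eta^+)(1-\eta^-)\one_P$ can be used in \eqref{e:sub}. In $P\cap5w_k^\pm$, the functions $f$ and $\varphi_i$ are $\lesssim d_{w_k^\pm}$, and they have energy $\lesssim\beta_k$ by \eqref{e:energy}. By H\"older's inequality and \eqref{e:cutoff}, removing the cutoffs changes the integral in \eqref{e:sub} by at most $C\beta_k$. Hence
\[
\int_P\A(\nabla f)\cdot\nabla\varphi_i\,dm_{N_j}\leq C\beta_k,\qquad i=1,2.
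\]
H\"older's inequality now gives
\begin{align*}
E_1&\leq E_2^{1/Q'}E_1^{1/Q}+C\beta_k,\\
E_1+E_2&\leq E_3^{1/Q'}\bigl(E_1^{1/Q}+E_2^{1/Q}\bigr)+C\beta_k\leq(2E_3)^{1/Q'}(E_1+E_2)^{1/Q}+C\beta_k.
\end{align*}
By Young's inequality, $E_1\leq E_2+C\beta_k$ and $E_1+E_2\leq2E_3+C\beta_k$. Therefore
\[
3E_1\leq E_1+E_2+E_3+C\beta_k.
\]
Adding the same estimate on the left of $L$ and using $3s_k=s_{k-1}$ proves \eqref{e:rec}. Iteration gives $\Theta_k\lesssim k^33^{-k}M$.

Finally, let $w\in\W_k(W)$ be an $L$-square. Apply Lemma \ref{l:lower} to the segment $L\cap w$ and to a path from a maximum point of $f_j$ in $w$ to $\partial(3w)$, as provided by (MP). This gives
\[
m_w\bigl(\sup_wf_j\bigr)^Q\lesssim\E_{N_j}(f_j;Aw).
\]
There is a constant $k_1$ such that, for $k\geq k_0+k_1$, the sets $Aw$ lie in $\Pi_{k-k_1}$, and they have bounded overlap. Summing and letting $j\to\infty$ gives \eqref{e:decay} for these $k$. For the remaining $k$, use $\sup_wh^-\leq d_w$ and (F3).
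\end{proof}

We now combine this decay with the chain inequality (F4).

\begin{lemma}\label{l:light}
If $h$ is flat and $w$ is an $L$-square, then $\osc_{L\cap w}h\gtrsim d_w$.
\end{lemma}

\begin{proof}
Otherwise, by rescaling and \eqref{e:compact}, some flat $h$ vanishes on the mid-line $L$ of $S$. Let $W$ be the square of level two at the centre of $S$. Lemma \ref{l:decay}, applied to $h$ and to $-h$, gives
\[
\sum_wm_wd_w^Q\lesssim k^33^{-k},
\]
where $w$ runs through the $L$-squares in $\W_k(W)$. For these squares,
\[
\sum_w(m_w/m_W)^{-1/(Q-1)}=\bigl(2+2^{-1/(Q-1)}\bigr)^k.
\]
By (F4) and H\"older's inequality,
\[
1\lesssim\Bigl(\sum_wd_w\Bigr)^Q\lesssim k^3\Bigl(\tfrac13\bigl(2+2^{-1/(Q-1)}\bigr)^{Q-1}\Bigr)^k.
\]
Lemma \ref{l:Q} gives $(2+2^{-1/(Q-1)})^{Q-1}<2.54^{1.1}<2.8$. So the right-hand side tends to zero as $k\to\infty$, a contradiction.
\end{proof}

\section{Non-existence of flat functions}\label{s:non}

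We first exclude the following situation.
\begin{itemize}
\item[$(*)$] The function $h$ is flat, $L$ is a mid-line, and $z_0\in L\cap S^\circ$. For some closed square $B$ centred at $z_0$, we have $h\geq h(z_0)=0$ on the closed right half $\Omega$ of $B$.
\end{itemize}
In the situation $(*)$, let $R$ be the reflection in $L$ and put $\tilde h:=-h\circ R$. After shrinking $B$, the functions $\tilde h_j:=-h_j\circ R$ are $N_j$-harmonic near $B$ for large $j$. Thus (MP) applies to $\tilde h-sh$ for every $s\in\mathbb R$.

All points and squares considered below are so close to $z_0$, and the squares so small, that the bounded dilates we use lie in the interior of $B$. For $z\in\Omega\setminus L$, let $w(z)$ be a largest triadic square containing $z$ for which $(A+2)w(z)$ misses $L$. Its side is comparable to $\dist(z,L)$.

\begin{lemma}\label{l:near}
Assume $(*)$, and let $z\in\Omega\setminus L$ be close to $z_0$.
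\begin{itemize}
\item[(a)] $h(z)\gtrsim d_{w(z)}$ and $|h(z)+\tilde h(z)|\lesssim d_{w(z)}$.
\item[(b)] There is $z'$ with $|z'-z|\leq3^{-|w(z)|-1}$ and $h(z')-h(z)\gtrsim d_{w(z)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Harnack's inequality, $d_{w(z)}\leq\sup_{w(z)}h\lesssim h(z)$. The second bound holds because $z$ and $Rz$ lie in a bounded dilate of $w(z)$.

(b) Take a square $w'\ni z$, a fixed number of generations below $w(z)$, such that $(A+2)w'$ has diameter at most $3^{-|w(z)|-1}$. Let $z'$ maximize $h$ on $(A+2)w'$. Harnack's inequality for $h(z')-h$ gives $h(z')-h(z)\gtrsim d_{w'}\gtrsim d_{w(z)}$.
\end{proof}

\begin{lemma}\label{l:path}
Assume $(*)$. There is $c_1>0$ such that, for every small square $w$ close to $z_0$, each path in $\Omega$ from $w$ to $\partial(7w)$ contains a point of $7w$ at which $h\geq c_1d_w$.
\end{lemma}

\begin{proof}
Stop the path when it first reaches $\partial(7w)$, and let $k$ be a large constant. If the path contains a point $z$ with $\dist(z,L)\geq3^{-|w|-k}$, then Lemma \ref{l:near}-(a) and (F1) give $h(z)\geq c(k)d_w$.

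Otherwise the path stays within distance $3^{-|w|-k}$ of $L$. It then passes through every height attained in some $L$-square $w'\subset7w$ of level $|w|$. Since $h\geq0$ on $L\cap B$, Lemma \ref{l:light} gives $p\in L\cap w'$ with $h(p)\geq cd_w$, where $c$ does not depend on $k$. By (F2), we can fix $k$ so that $h\geq\frac c2d_w$ at a point of the path with the same height as $p$.
\end{proof}

\begin{proposition}\label{p:contact}
The situation $(*)$ does not occur.
\end{proposition}

\begin{proof}
Assume $(*)$. By Lemma \ref{l:near}-(a), $h>0$ on $\Omega\setminus L$ near $z_0$, and
\[
c_*:=\limsup_{\Omega\setminus L\ni z\to z_0}\frac{\tilde h(z)}{h(z)}<\infty.
\]
Note also that $\tilde h=-h\leq0$ on $L\cap B$. The function $e:=h-\tilde h=h+h\circ R$ is invariant under $R$, satisfies (MP), and equals $2h$ on $L$.

Suppose first that $c_*<1$. Then $e\geq c'h$ on $\Omega$ near $z_0$, for some $c'>0$. Let $w$ be a small $L$-square containing $z_0$, and let $\varepsilon>0$. By (MP), a path in $7w\cap\{e<\varepsilon\}$ joins $z_0$ to $\partial(7w)$. Reflecting the parts of this path that lie to the left of $L$, we obtain a path in $\Omega$ on which $h<\varepsilon/c'$. For small $\varepsilon$ this contradicts Lemma \ref{l:path}. Hence $c_*\geq1$.

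\smallskip
\emph{Step 1: a tilted comparison function.}
If $z\in\Omega\setminus L$ is close to $z_0$ and $\tilde h(z)>0$, then $h(z)\asymp d_{w(z)}$ by Lemma \ref{l:near}-(a). So there is a constant $\delta\in(0,1)$ such that the point $z'$ of Lemma \ref{l:near}-(b) satisfies $h(z')\geq(1+2\delta)h(z)$.

Let $\tau\in(0,1)$ be small. \emph{No implicit constant below depends on $\tau$.} Put $\varepsilon:=\tau\delta/4$. Choose a neighbourhood $U$ of $z_0$ with $\tilde h\leq(c_*+\varepsilon)h$ on $U\cap\Omega$. Then choose $z_*\in\Omega\setminus L$, very close to $z_0$, with $\tilde h(z_*)\geq(c_*-\varepsilon)h(z_*)$. Set
\begin{gather*}
w_*:=w(z_*),\qquad T:=h(z_*)\asymp d_{w_*},\qquad\lambda:=\tau(1+\delta)T,\\
s:=c_*+\varepsilon+\tau>1,\qquad G:=\tilde h-sh+\lambda.
\end{gather*}
With $b:=\tau\delta T/8\asymp\lambda$, we have
\begin{equation}\label{e:G}
G(z_*)\geq4b,\qquad G\leq\tau\bigl((1+\delta)T-h\bigr)\leq\lambda\quad\text{on }U\cap\Omega.
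\end{equation}

Let $O$ be the component of $\Omega\cap\{G>0\}$ containing $z_*$. By (F2) there is an ancestor $W$ of $w_*$, a bounded number of generations above it, with $Aw_*\subset7W$ and $c_1d_W>(1+\delta)T$. We take $z_*$ so close to $z_0$ that $7W\subset U$. By \eqref{e:G}, $h<(1+\delta)T$ on $O\cap U$. So Lemma \ref{l:path} shows that $O$ does not reach $\partial(7W)$.

By (MP), $O$ meets $L$. Fix $p\in O\cap L$, and let $w_0$ be a smallest $L$-square containing $p$ with $c_1d_{w_0}\geq2\lambda$. By (F1) and (F2), for small $\tau$ this square exists and
\[
d_{w_0}\asymp\lambda,\qquad k:=|w_0|-|W|\to\infty\quad\text{as }\tau\downarrow0.
\]
In particular, we may assume that $9w_0$ is disjoint from $Aw_*$.

\smallskip
\emph{Step 2: $O$ meets $L$ only in $7w_0$.}
On $O$ we have
\[
e=\lambda-G-(s-1)h<\lambda.
\]
Let $p'\in O\cap L$, and join $p$ to $p'$ by a path in $O$. This path and its mirror image form a closed curve on which $e<\lambda$. The path stays in a closed half-plane bounded by $L$. Hence the closed curve has winding number $\pm1$ about every point of the segment $[p,p']$ that it does not pass through. Such a point lies in a bounded component of the complement of the curve.

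By (MP), $2h=e\leq\lambda$ on $[p,p']$. Since $\lambda/2<c_1d_{w_0}$, Lemma \ref{l:path} shows that $p'\in7w_0$.

\smallskip
\emph{Step 3: an upper bound for $m_{w_0}\lambda$.}
By Lemma \ref{l:path}, a path in $O$ from $p$ to $z_*$ contains a point $q\in7w_0$ with $h(q)\geq2\lambda$. Since $G(q)>0$,
\[
h^-(Rq)=\tilde h(q)>sh(q)-\lambda\geq\lambda.
\]
The point $Rq$ lies in an $L$-square of level $|w_0|-2$ that meets $7w_0$. Apply Lemma \ref{l:decay} to the ancestor of this square of level $|W|$, keeping only one term of the sum. This gives
\[
m_{w_0}\lambda^Q\lesssim k^33^{-k}m_WT^Q.
\]
Since $m_{w_0}\lesssim2^km_W$, we conclude that
\begin{equation}\label{e:small}
\Bigl(\frac{m_{w_0}\lambda}{m_WT}\Bigr)^Q\lesssim k^3\Bigl(\frac{2^{Q-1}}3\Bigr)^k.
\end{equation}

\smallskip
\emph{Step 4: a weighted energy estimate.}
Let $G_j:=\tilde h_j-sh_j+\lambda$, and take $j$ so large that $|G_j-G|<b/2$ and $s|h_j-h|<\lambda$ on $B$. On $\Omega$ define
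\[
g:=(G_j-b)^+\one_O,\qquad V:=sh_j+2\lambda.
\]
The function $g$ vanishes near the relative boundary of $O$, so $g\in W^{1,Q}(\Omega)$. By \eqref{e:G}, $0\leq g\leq\lambda$. Hence $V-g\geq h\geq0$.

By \eqref{e:cutoff} there is $\chi:S\to[0,1]$ with $\chi=0$ on $7w_0$, $\chi=1$ outside $9w_0$, and $\E_{N_j}(\chi;S)\lesssim m_{w_0}$. By Steps 1 and 2, $\chi g$ vanishes on $\partial\Omega$. So $\chi gV$ and $\chi g^2$, extended by zero, are valid test functions.

Write $\xi:=\nabla V=s\nabla h_j$ and $\zeta:=\nabla\tilde h_j$. Then $\nabla g=\zeta-\xi$ a.e.\ on $\{g>0\}$, and $\nabla g=0$ a.e.\ elsewhere. As $Q>2$,
\[
D:=(\A(\zeta)-\A(\xi))\cdot\nabla g\gtrsim|\nabla g|^Q.
\]
Young's inequality $Q\A(\xi)\cdot\zeta\leq|\zeta|^Q+(Q-1)|\xi|^Q$ can be rearranged as
\begin{equation}\label{e:young}
(\A(\zeta)-\A(\xi))\cdot\xi\geq(Q-1)\A(\xi)\cdot\nabla g-D\qquad\text{a.e.\ on }\{g>0\}.
\end{equation}

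Both $V$ and $\tilde h_j$ are $N_j$-harmonic. Test the difference of their equations with $\chi gV$, and the equation for $V$ with $\chi g^2$. With all integrals taken over $\Omega$ against $m_{N_j}$, we get
\begin{gather*}
\int\chi VD+\int\chi g\,(\A(\zeta)-\A(\xi))\cdot\xi=-\int gV(\A(\zeta)-\A(\xi))\cdot\nabla\chi,\\
2\int\chi g\,\A(\xi)\cdot\nabla g=-\int g^2\A(\xi)\cdot\nabla\chi.
\end{gather*}
On $9w_0\cap\Omega$ we have $V\lesssim\lambda$, because $h(p)\leq\lambda/2$ and $d_{w_0}\asymp\lambda$. Combine the two identities with \eqref{e:young}, and then use H\"older's inequality and \eqref{e:energy}. For large $j$ this gives
\begin{equation}\label{e:upper}
\int\chi h|\nabla g|^Q\lesssim\int\chi(V-g)D\lesssim\lambda^2\int_{9w_0\cap\Omega}\bigl(|\xi|^{Q-1}+|\zeta|^{Q-1}\bigr)|\nabla\chi|\lesssim m_{w_0}\lambda^{Q+1}.
\end{equation}

We now bound the left-hand side from below. On $Aw_*$ we have $\chi=1$, and $h\gtrsim T$ by Lemma \ref{l:near}-(a). By (MP) and \eqref{e:G}, a path in $3w_*\cap\{G>3b\}$ joins $z_*$ to $\partial(3w_*)$. It lies in $O$, and $g\geq b$ on it. By (MP) and the choice of $\delta$, a path in $3w_*\cap\{h>(1+\delta)T\}$ joins $z_*'$ to $\partial(3w_*)$. On this path $G<0$ by \eqref{e:G}, so $g=0$.

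Both paths have diameter at least $\frac233^{-|w_*|}$, so Lemma \ref{l:lower} gives
\[
\int\chi h|\nabla g|^Q\gtrsim T\,\E_{N_j}(g;Aw_*)\gtrsim Tm_W\lambda^Q.
\]
Together with \eqref{e:upper}, this yields $m_WT\lesssim m_{w_0}\lambda$. But $2^{Q-1}<3$ by Lemma \ref{l:Q}, so the right-hand side of \eqref{e:small} tends to zero as $\tau\downarrow0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{p:none}
Under Assumption \ref{a:loewner} there is no flat function.
\end{proposition}

\begin{proof}
Suppose that $h$ is flat. We first show that $h$ is monotone on each vertical segment in $S^\circ$. If not, then after possibly replacing $h$ by $-h$ there are $x$ and $y_1<y_2<y_3$ with
\[
h(x,y_2)<\min\{h(x,y_1),h(x,y_3)\}.
\]
Mid-lines are dense. So there is a thin rectangle $[x_1,x_2]\times[y_1,y_3]$, whose vertical sides lie on mid-lines, on which the minimum of $h$ is smaller than all values on the horizontal sides. By (MP), this minimum is attained at an interior point of a vertical side. After subtracting a constant and, if necessary, reflecting $S$, we are in the situation $(*)$. This contradicts Proposition \ref{p:contact}.

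Exchanging the coordinates, we see that $h$ is also monotone on horizontal segments. Hence $h$ has bounded variation. Its distributional gradient $Dh$ is a non-zero vector measure, and for every open axis-parallel square $B\subset S^\circ$ of side $r$,
\begin{equation}\label{e:BV}
|Dh|(B)\leq2r\osc_Bh.
\end{equation}
By the Besicovitch differentiation theorem \cite[Section 2.4]{AFP}, there are $z\in S^\circ$ and a unit vector $\mathbf v$ such that
\[
|\mathbf v\cdot Dh|(B(z,r))=o\bigl(|Dh|(B(z,r))\bigr)\qquad\text{as }r\downarrow0.
\]
Let $z\in w_n\in\W_n$ and $h^{(n)}:=(h\circ F_{w_n}-h(z))/d_{w_n}$. By \eqref{e:BV} and (F1),
\[
|\mathbf v\cdot Dh^{(n)}|(S^\circ)\leq3^nd_{w_n}^{-1}\,|\mathbf v\cdot Dh|\bigl(B(z,2\cdot3^{-n})\bigr)\to0.
\]
By \eqref{e:compact}, a subsequence converges to a flat function with $d_S=1$ that is constant along lines parallel to $\mathbf v$. From now on $d_w$ refers to this limit.

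Let $w\in\W_k$ lie in the central square of level one. Let $I$ be the intersection of $S$ with the line through the centre of $w$ parallel to $\mathbf v$. The segment $I$ meets $\lesssim3^k$ squares $w'\in\W_k$. Each of them can be translated into $3w$ in the direction $\mathbf v$, so $d_{w'}\lesssim d_w$. By (F4), $d_w\gtrsim3^{-k}$.

Summing over these $w$ and using (F3) gives $1\gtrsim10^k3^{-kQ}$ for all $k$. This contradicts Lemma \ref{l:Q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $(X,d_0)$ were quasisymmetric to a Loewner space, then Assumption \ref{a:loewner} could be satisfied by Proposition \ref{p:sym}. Propositions \ref{p:flat} and \ref{p:none} would then contradict each other. This proves (a). Part (b) follows from (a) and Proposition \ref{p:clp}.
\end{proof}

\appendix
\section{Auxiliary facts}\label{s:app}

Assumption \ref{a:loewner} is in force in this appendix.

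\subsection{Cutoff functions}

\begin{proposition}\label{p:cutoff}
For each odd $a$ and all $N\geq|w|$ there is a Lipschitz function $\eta:S\to[0,1]$ satisfying \eqref{e:cutoff}, with a constant depending on $a$.
\end{proposition}

\begin{proof}
By taking a maximum over the squares of level $|w|$ in $aw$, we reduce to $a=1$. By quasisymmetry there is a constant $c>0$ such that
\[
\eta_0(z):=\bigl(1-\theta(\iota(z),\iota(w))/(c\ell_w)\bigr)^+
\]
vanishes on the closure of $S\setminus3w$. Let $\eta$ agree with $\eta_0$ at the vertices of the grid of level $N$ and be bilinear on each $w'\in\W_N$. Then $\eta=1$ on $w$ and $\eta=0$ outside $3w$. By (P3), $|\nabla\eta|\lesssim3^N\ell_{w'}/\ell_w$ on $w'$. Hence, by \eqref{e:l3},
\[
\E_N(\eta;S)\lesssim\ell_w^{-Q}\sum_{w'\in\W_N,\ w'\subset3w}m_{w'}\ell_{w'}^Q\lesssim m_w.\qedhere
\]
\end{proof}

\subsection{Compactness of harmonic functions}

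\begin{proposition}\label{p:equi}
Let $u_j$ be uniformly bounded $N_j$-harmonic functions on $S^\circ$, with $N_j\to\infty$. Then a subsequence converges locally uniformly.
\end{proposition}

\begin{proof}
Let $|w|\leq N_j$ and $(A+4)w\subset S^\circ$. Apply Lemma \ref{l:harmonic}-(c) to $u_j-\min_{(A+4)w}u_j$ on the nine squares that form $3w$. This gives
\[
\osc_{3w}u_j\leq(1-c)\osc_{(A+4)w}u_j
\]
for a constant $c>0$. The set $(A+4)w$ lies in $3w'$, where $w'$ is the ancestor of $w$ a fixed number of generations above it.

By iteration, for each compact $Z\subset S^\circ$ there are $C$ and $\beta>0$ such that $\osc_{3w}u_j\leq C3^{-\beta|w|}$ whenever $w$ meets $Z$ and $C\leq|w|\leq N_j$. Since $N_j\to\infty$ and each $u_j$ is continuous, the sequence is equicontinuous on $Z$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

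\bibitem{AEB1} R. Anttila and S. Eriksson-Bique, On constructions of fractal spaces using replacement and the combinatorial Loewner property, preprint, 2024.

\bibitem{AEB2} R. Anttila and S. Eriksson-Bique, Iterated graph systems and the combinatorial Loewner property, preprint, 2024.

\bibitem{AEB3} R. Anttila and S. Eriksson-Bique, Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension, arXiv:2604.19600.

\bibitem{AER} R. Anttila, S. Eriksson-Bique and L. Rainio, Conformal dimension and its attainment on self-similar Laakso-type fractal spaces, arXiv:2601.14241.

\bibitem{BB} M. T. Barlow and R. F. Bass, Brownian motion and harmonic analysis on Sierpi\'nski carpets, \emph{Canad. J. Math.} \textbf{51} (1999), 673--744.

\bibitem{BoK} M. Bonk and B. Kleiner, Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary, \emph{Geom. Topol.} \textbf{9} (2005), 219--246.

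\bibitem{BK} M. Bourdon and B. Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, \emph{Groups Geom. Dyn.} \textbf{7} (2013), 39--107.

\bibitem{CS} L. Caffarelli and S. Salsa, \emph{A Geometric Approach to Free Boundary Problems}, American Mathematical Society, 2005.

\bibitem{Che} J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, \emph{Geom. Funct. Anal.} \textbf{9} (1999), 428--517.

\bibitem{CE} J. Cheeger and S. Eriksson-Bique, Thin Loewner carpets and their quasisymmetric embeddings in $S^2$, \emph{Comm. Pure Appl. Math.} \textbf{76} (2023), 225--304.

\bibitem{DEB} G. C. David and S. Eriksson-Bique, Analytically one-dimensional planes and the combinatorial Loewner property, arXiv:2408.17279.

\bibitem{Hei} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

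\bibitem{HK} J. Heinonen and P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, \emph{Acta Math.} \textbf{181} (1998), 1--61.

\bibitem{KM20} N. Kajino and M. Murugan, On singularity of energy measures for symmetric diffusions with full off-diagonal heat kernel estimates, \emph{Ann. Probab.} \textbf{48} (2020), 2920--2951.

\bibitem{KM23} N. Kajino and M. Murugan, On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions, \emph{Invent. Math.} \textbf{231} (2023), 263--405.

\bibitem{Kle} B. Kleiner, The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity, in \emph{International Congress of Mathematicians}, Vol. II, European Mathematical Society, 2006, 743--768.

\bibitem{KS} B. Kleiner and A. Schioppa, PI spaces with analytic dimension 1 and arbitrary topological dimension, \emph{Indiana Univ. Math. J.} \textbf{66} (2017), 495--546.

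\bibitem{MS} M. Murugan and R. Shimizu, First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet, arXiv:2308.06232.

\end{thebibliography}

\end{document}
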